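# Restricted projections in ℝ³: beyond the conjectured exceptional set bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A\subset\mathbb R^3$ be a Borel set of dimension $\alpha$, and project it onto the lines spanned by a non-degenerate $C^2$ curve. For $s\le\min\{1,\alpha\}$, we show that the directions in which the projection has dimension less than $s$ form a set of dimension at most $\max\{0,\,2s-\alpha,\,\frac37(3s-\alpha)\}$. This improves the estimates of Gan–Guth–Maldague and Pramanik–Yang–Zahl. It proves and strengthens a conjecture of Green, Harris, Ou, Ren and Tammen, and it is sharp for $s\ge 4\alpha/5$. For sets of equal Hausdorff and packing dimension we obtain the sharp bound for every $s$.

## 1. Introduction

Write $\dim$ for Hausdorff dimension and $\dim_P$ for packing dimension. A $C^2$ curve $\gamma:[0,1]\to\mathbb R^3$ is *non-degenerate* if $\det(\gamma,\gamma',\gamma'')$ never vanishes. For a Borel set $A\subset\mathbb R^3$ with $\dim A=\alpha$, put
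$$\rho_\theta(x)=\gamma(\theta)\cdot x,\qquad E_s(A)=\{\theta:\dim\rho_\theta(A)<s\}.$$
We consider $0\le s\le\min\{1,\alpha\}$, since for larger $s$ every direction is exceptional.

### Previous results

The best previous estimates known to me are the following.

* Gan, Guth and Maldague [GGM]: $\dim E_s(A)\le\max\{0,1+\frac{s-\alpha}2\}$.
* Pramanik, Yang and Zahl [PYZ]: $\dim E_s(A)\le s$.
* He [He]: $\dim E_s(A)=0$ for $s\le\alpha/3$.
* Green, Harris, Ou, Ren and Tammen [GHORT]: Furstenberg-type estimates for sine waves, one of which corresponds to the bound $\max\{0,1+s-\frac23\alpha\}$.

In [GHORT, Conjecture 1.4] it is conjectured, for $\gamma_\circ(\theta)=(\cos\theta,\sin\theta,1)$, that
$$\dim E_s(A)\le\max\{0,\tfrac12(3s-\alpha)\}.\tag{1.1}$$
This would imply all four bounds. It was known for $s\le\alpha/3$, for $s=\alpha$ and for $s=1$.

Recently Xie [X] proved the analogue of the case $s=1$ for circular Furstenberg sets. Cohen, Shmerkin, Wang and Zakharov [CSWZ] proved Marstrand-type theorems for measures on directions that avoid great circles locally at every scale. Measures on a smooth curve do not have that property.

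### New results

**Theorem 1.** For every non-degenerate $C^2$ curve, every Borel set $A$ of dimension $\alpha$, and $0\le s\le\min\{1,\alpha\}$,
$$\dim E_s(A)\le\max\{0,\ 2s-\alpha,\ \tfrac37(3s-\alpha)\}.$$

This proves (1.1), and is strictly stronger than (1.1) whenever $\alpha/3<s<\alpha$. In particular, for $1<\alpha<3$ it improves [GGM] even at $s=1$.

**Theorem 2.** If in addition $\dim_PA=\alpha$, then
$$\dim E_s(A)\le\max\{0,\ 2s-\alpha,\ \tfrac13(3s-\alpha)\}.$$

**Theorem 3.** Let $\gamma$ be $(1,\theta,\theta^2)$ or $\gamma_\circ$. Let $\alpha/3<s\le\min\{1,\alpha\}$ and $\varepsilon>0$. There is a compact set $A$ with $\dim A=\dim_PA=\alpha$ and
$$\dim E_s(A)\ge\max\{2s-\alpha,\ \tfrac13(3s-\alpha)\}-\varepsilon .$$

Thus Theorem 2 is sharp for all parameters, and Theorem 1 is sharp for $s\ge4\alpha/5$. For example, when $1<\alpha\le5/4$ the sharp bound for $\dim E_1(A)$ is $2-\alpha$, while [GGM] gives $(3-\alpha)/2$. I do not determine the sharp bound for arbitrary Borel sets when $\alpha/3<s<4\alpha/5$.

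The proof also applies to planes. Let $\pi_\theta$ be the orthogonal projection onto $\gamma(\theta)^\perp$.

**Theorem 4.** If $\gamma$ is $C^3$ and non-degenerate and $0\le s\le\min\{2,\alpha\}$, then
$$\dim\{\theta:\dim\pi_\theta(A)<s\}\le\max\{0,\ 2s-\alpha-1,\ \tfrac37(3s-2\alpha)\}.$$

This improves the bound $\max\{0,1+s-\alpha\}$ of [GGGHMW].

### Method

We record the masses of $\delta^a\times\delta^b\times\delta^c$ boxes adapted to $\gamma$ in a submodular function $F(a,b,c)$. The planar theorem of Ren and Wang [RW], which builds on work of Orponen and Shmerkin [OS], compares $F_a$ with $F_b$ on one side of the plane $a-2b+c=0$. It compares $F_b$ with $F_c$ on the other side. Submodularity prevents $\nabla F$ from jumping across this plane, so both comparisons hold on it. The rest is a real-variable argument.

The function $F$ is a three-parameter version of the branching functions in [OS, RW]. Exposing a lower-dimensional problem inside anisotropic boxes is in the spirit of [GLYZ]. Lemma 8 was suggested by the density theorems of Schnirelmann and Mann for sumsets.

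## 2. The profile of an exceptional set

### The planar input

Let $|S|_\Delta$ be the $\Delta$-covering number of $S$. Call $S$ a $(\Delta,\kappa,C)$-set if $|S\cap B(z,\varrho)|_\Delta\le C\varrho^\kappa|S|_\Delta$ for all $z$ and all $\Delta\le\varrho\le1$.

We use [RW, Theorem 4.1]. Given $\kappa\in(0,2]$, $w\in(0,1]$ and $\varepsilon>0$, there is $\eta>0$ such that the following holds for small $\Delta$. Take a $(\Delta,\kappa,\Delta^{-\eta})$-set of dyadic $\Delta$-squares in the unit square. For each square, take $\sim M$ dyadic $\Delta$-tubes that meet it and form a $(\Delta,w,\Delta^{-\eta})$-set. Then the number of distinct tubes is $\gtrsim M\Delta^{\varepsilon-\min\{\kappa,(\kappa+w)/2,1\}}$.

The following consequence is standard.

**Lemma 5.** For $\kappa,w,\varepsilon$ as above there is $\eta>0$ such that the following holds for small $\Delta$. Let $S\subset[-1,1]^2$ and $\Phi\subset[-1,1]$, and let $S_\phi\subset S$ for $\phi\in\Phi$. Suppose that, for all balls $B_\varrho$ of radius $\varrho\in[\Delta,1]$,
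$$|S\cap B_\varrho|_\Delta\le\Delta^{-\eta}(\varrho/\Delta)^\kappa,\qquad|\Phi\cap B_\varrho|_\Delta\le\Delta^{-\eta}(\varrho/\Delta)^w .$$
Suppose also that $|\Phi|_\Delta\ge\Delta^{\eta-w}$ and $|S_\phi|_\Delta\ge\Delta^{\eta-\kappa}$ for every $\phi\in\Phi$. Then for some $\phi\in\Phi$,
$$|\{Y_1+\phi Y_2:Y\in S_\phi\}|_\Delta\ge\Delta^{\varepsilon-\min\{\kappa,(\kappa+w)/2,1\}}.$$

*Proof.* Pass to a maximal $\Delta$-separated subset of $\Phi$. Join a dyadic square to $\phi$ if it meets $S_\phi$. By double counting and dyadic pigeonholing, at least $\Delta^{O(\eta)-\kappa}$ squares have degree $\sim M$, for some $M\ge\Delta^{O(\eta)-w}$.

For each edge at one of these squares, take the dyadic tube containing a line $Y_1+\phi Y_2=\mathrm{const}$ through a point of $S_\phi$ in the square. The hypotheses of [RW] hold with constants $\Delta^{-O(\eta)}$. The number of tubes is at most a constant times the sum, over $\phi$, of the covering numbers in the conclusion. Divide by $\#\Phi\lesssim\Delta^{-\eta-w}$. ∎

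### Profiles

For $x,y,w\in[0,1]$ write
$$x\succeq_w y\quad\Longleftrightarrow\quad w=0,\ \text{ or }\ x=1,\ \text{ or }\ y=0,\ \text{ or }\ x\ge y+w .$$
For fixed $w$ this is a closed condition on $(x,y)$. It is equivalent to $1-y\succeq_w1-x$.

A *profile* is a pair of functions $F:\mathbb R^3\to\mathbb R$ and $\tau:[0,\infty)\to\mathbb R$ with the following properties, where $w=\tau'$.

* **(P1)** $F$ and $\tau$ are nondecreasing and 1-Lipschitz in each variable, and $\tau(0)=0$.
* **(P2)** $F$ is submodular: $F_{ab},F_{ac},F_{bc}\le0$ as distributions.
* **(P3)** For almost every $(a,b,c)$ with $a>b>c$,
$$F_a\succeq_{w(a-b)}F_b\ \text{ if }a-b>b-c,\qquad F_b\succeq_{w(b-c)}F_c\ \text{ if }a-b<b-c .$$

**Proposition 6.** Let $\alpha,s>0$ and $0<t<\dim E_s(A)$. There is a profile such that
$$\begin{gathered}F(a,b,c)=F(a_+,b_+,c_+),\qquad F(1,0,0)\le s,\\ F(y,y,y)\ge\alpha y\quad\text{and}\quad\tau(y)\ge ty\qquad(0\le y\le1).\end{gathered}\tag{2.1}$$
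If $\dim_PA=\alpha$, we can also arrange that $F(y,y,y)=\alpha y$ on $[0,1]$.

*Proof.* **Step 1: choosing scales.** For each large integer $k$, choose a compact $K\subset A$ carrying a probability measure $\mu$ with $\mu(B_\varrho)\le C_k\varrho^{\alpha-1/k}$. If $\dim_PA=\alpha$, then $A$ is covered by countably many closed sets of upper box dimension less than $\alpha+1/k$. In that case we may also require $|K|_\varrho\le C_k\varrho^{-\alpha-1/k}$ for $\varrho\le1$. After a dilation, $K$ lies in the unit ball.

The set $\{\theta:\mathcal H^s_\infty(\rho_\theta K)=0\}$ is a $G_\delta$ set containing $E_s(A)$. It therefore has a compact subset $\Theta$ carrying a probability measure $\nu$ with $\nu(B_\varrho)\le C_k\varrho^t$.

Fix $n_0\ge k(2+\log_2C_k)$. For $\theta\in\Theta$, cover $\rho_\theta K$ by finitely many open intervals of length at most $2^{-n_0}$ with $\sum|I|^s\le1$. Each cover also works for nearby $\theta$, so we can choose the covers to be constant on the pieces of a finite Borel partition of $\Theta$.

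Sort the intervals by dyadic length. Since $\sum_{n\ge n_0}n^{-2}<1$, we find $\delta=2^{-n}$ with $n\ge n_0$ and a Borel set $\Omega\subset K\times\Theta$ such that
$$(\mu\times\nu)(\Omega)\ge n^{-2},\qquad|\rho_\theta(\Omega_\theta)|_\delta\lesssim\delta^{-s}\ \text{ for all }\theta .$$
Here $\Omega_\theta=\{x:(x,\theta)\in\Omega\}$. All these objects depend on $k$, and $o(1)$ refers to $k\to\infty$. Note that $C_k=\delta^{-o(1)}$.

**Step 2: uniformization.** For $\mathbf a=(a,b,c)$ let
$$B_\theta(\mathbf a)=\{v:|\gamma(\theta)\cdot v|\le\delta^a,\ |\gamma'(\theta)\cdot v|\le\delta^b,\ |\gamma''(\theta)\cdot v|\le\delta^c\}.$$
Let $\mathcal Q_\theta(\mathbf a)$ be the partition of $\mathbb R^3$ obtained by cutting these three coordinates into dyadic intervals of lengths $2^{-\lfloor na\rfloor},2^{-\lfloor nb\rfloor},2^{-\lfloor nc\rfloor}$.

Fix an integer $N$. For each $\mathbf a$ in the grid $(N^{-1}\mathbb Z\cap[-N,N])^3$, delete from $\Omega$ the pairs $(x,\theta)$ whose cell $Q\in\mathcal Q_\theta(\mathbf a)$ satisfies $\mu(3Q)>n^3\mu(Q)$ or $\mu(Q)<\delta^{3N+1}$. Do the same with $\nu$ and the dyadic intervals of length $2^{-\lfloor nr\rfloor}$, for $r\in N^{-1}\mathbb Z\cap[0,N]$. This deletes measure $O_N(n^{-3})$.

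Next, pigeonhole so that each of the finitely many numbers $\log\mu(Q)/\log\delta$, and each of their analogues for $\nu$, is constant on $\Omega$ up to $1/N$. This costs a factor depending only on $N$. Let $N\to\infty$ with $k$, so slowly that $N=o(n)$ and $(\mu\times\nu)(\Omega)=\delta^{o(1)}$.

Pick $\theta_0$ with $\mu(\Omega_{\theta_0})=\delta^{o(1)}$, and let $\mu_0$ be $\mu$ conditioned on $\Omega_{\theta_0}$. Put
$$F_k(\mathbf a)=n^{-1}H(\mu_0,\mathcal Q_{\theta_0}(\mathbf a)),$$
where $H$ is Shannon entropy in base 2. Since
$$0\le\sum_Q\mu_0(Q)\log_2\frac{\mu_0(Q)}{\mu(Q)}\le\log_2\frac1{\mu(\Omega_{\theta_0})}=o(n),$$
$F_k$ agrees on the grid with the pigeonholed values, up to $o(1)$. Define $\tau_k$ in the same way from $\nu$ conditioned on $\{\theta:\mu(\Omega_\theta)>0\}$.

By the basic entropy inequalities, $F_k$ is nondecreasing and submodular. It is 1-Lipschitz in each variable up to an additive error $1/n$, and $F_k(0)=o(1)$. Along a subsequence, $(F_k,\tau_k)$ therefore converges locally uniformly to a pair $(F,\tau)$ satisfying (P1) and (P2).

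A centred box contains a cell, and is contained in a tripled cell, at nearby grid points. Hence, for each fixed $C>0$,
$$\mu(x+CB_\theta(\mathbf a))=\delta^{F(\mathbf a)+o(1)},\qquad\nu(B(\theta,C\delta^r))=\delta^{\tau(r)+o(1)}.\tag{2.2}$$
This is uniform in $(x,\theta)\in\Omega$, and locally uniform in $\mathbf a$ and $r>0$.

The Frostman bounds give the two lower bounds in (2.1). The first identity in (2.1) holds because $K$ is bounded. The upper bounds on $F(1,0,0)$ and, when $\dim_PA=\alpha$, on $F(y,y,y)$ hold because entropy is at most the logarithm of the number of occupied cells.

**Step 3: proof of (P3).** Let $a>b>c$ with $a-b\ne b-c$, and put $r=\max\{a-b,b-c\}$. Assume that $F$ is differentiable at $\mathbf a$, that $\tau$ is differentiable at $r$, and that $w=\tau'(r)>0$. We treat two cases together.

* Case I, $r=a-b$: put $(\kappa_1,\kappa_2)=(F_a,F_b)(\mathbf a)$ and $\mathbf a^\xi=(a+\xi,b+\xi,c)$.
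* Case II, $r=b-c$: put $(\kappa_1,\kappa_2)=(F_b,F_c)(\mathbf a)$ and $\mathbf a^\xi=(a,b+\xi,c+\xi)$.

We may assume $\kappa_2>0$. Put $\kappa=\kappa_1+\kappa_2$, fix $\varepsilon>0$, and take $\eta$ from Lemma 5. Let $h>0$ be small and fixed, and put $\Delta=\delta^h$.

If $0\le a'-b'\le r$, $0\le b'-c'\le r$ and $|\theta-\theta'|\le\delta^r$, then
$$B_\theta(a',b',c')\subset CB_{\theta'}(a',b',c').\tag{2.3}$$
This follows from Taylor's theorem, since vectors in the first box have length $O(\delta^{c'})$. For small $h$, it applies to every $\mathbf a^\xi$ with $0\le\xi\le h$.

Cut $[0,1]$ into intervals $U$ of length between $\delta^r/4$ and $\delta^r/2$, with left endpoints $\theta_U$. For each $U$, tile $\mathbb R^3$ by translates $Q$ of $B_{\theta_U}(\mathbf a)$. By (2.2), (2.3) and bounded overlap, at most $\delta^{-F(\mathbf a)-\tau(r)-o(1)}$ of the products $Q\times U$ meet $\Omega$. Fix one in which $\Omega$ has measure at least $\delta^{F(\mathbf a)+\tau(r)+o(1)}$.

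Since $\mu(Q)\le\delta^{F(\mathbf a)-o(1)}$ and $\nu(U)\le\delta^{\tau(r)-o(1)}$, Fubini's theorem gives $U'\subset U$ with
$$\nu(U')\ge\delta^{\tau(r)+o(1)},\qquad\mu(\Omega_\theta\cap Q)\ge\delta^{F(\mathbf a)+o(1)}\quad(\theta\in U').$$

For $x\in Q$, let $v$ be $x$ minus the centre of $Q$, and put $v_j=\gamma^{(j)}(\theta_U)\cdot v$.

In Case I, set $Y(x)=(\delta^{-a}v_0,\delta^{-b}v_1)$ and $\phi(\theta)=\delta^{-r}(\theta-\theta_U)$. Then
$$\delta^{-a}\gamma(\theta)\cdot v=Y_1+\phi(\theta)Y_2+O(\delta^{r-(b-c)}).$$

In Case II, let $\mathbf n$ be orthogonal to $\gamma(\theta_U)$ and $\gamma'(\theta_U)$, with $\mathbf n\cdot\gamma''(\theta_U)=1$. Set $Y(x)=(\delta^{-b}v_1,\delta^{-c}v_2)$ and $\phi(\theta)=\delta^{-r}\mathbf n\cdot\gamma'(\theta)$. Since $v=v_2\mathbf n+O(\delta^b)$,
$$\delta^{-b}\gamma'(\theta)\cdot v=Y_1+\phi(\theta)Y_2+O(\delta^r).$$

In both cases the error is $O(\Delta)$, and $\phi'=(1+o(1))\delta^{-r}$ on $U$.

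Let $\Phi=\phi(U')$, $S_{\phi(\theta)}=Y(\Omega_\theta\cap Q)$ and $S=\bigcup_{\phi\in\Phi}S_\phi$. Points of $Q$ whose $Y$-images are within $O(\delta^\xi)$ differ by an element of $CB_{\theta_U}(\mathbf a^\xi)$. Points with $\Delta$-separated images are the centres of disjoint translates of $C^{-1}B_{\theta_U}(\mathbf a^h)$. Comparing masses by (2.2) and (2.3) gives, for $0\le\xi\le h$,
$$|S\cap B_{\delta^\xi}|_\Delta\le\delta^{F(\mathbf a^\xi)-F(\mathbf a^h)-o(1)},\qquad|S_\phi|_\Delta\ge\delta^{F(\mathbf a)-F(\mathbf a^h)+o(1)}.$$
In the same way,
$$|\Phi\cap B_{\delta^\xi}|_\Delta\le\delta^{\tau(r+\xi)-\tau(r+h)-o(1)},\qquad|\Phi|_\Delta\ge\delta^{\tau(r)-\tau(r+h)+o(1)}.$$
By differentiability, the hypotheses of Lemma 5 hold if $h$ is small and then $k$ is large.

Let $\mathbf b=(a+h,b,c)$ in Case I and $\mathbf b=(a,b+h,c)$ in Case II. Fix $\theta\in U'$. Points of $\Omega_\theta\cap Q$ with $C\Delta$-separated values of $Y_1+\phi(\theta)Y_2$ are the centres of disjoint translates of $B_\theta(\mathbf b)$. These translates all lie in one translate of $C'B_\theta(\mathbf a)$. By (2.2), there are at most $\delta^{F(\mathbf a)-F(\mathbf b)-o(1)}\le\Delta^{-\kappa_1-\varepsilon}$ such points.

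Applying Lemma 5 and letting $\varepsilon\to0$ gives $\kappa_1\ge\min\{\kappa,(\kappa+w)/2,1\}$. Since $\kappa_1<\kappa$, either $\kappa_1=1$ or $\kappa_1\ge\kappa_2+w$. ∎

## 3. Restriction to the plane $a-2b+c=0$

Let $\mathbb H=\{(y,r):r>0\}$.

**Lemma 7.** Let $(F,\tau)$ be a profile and put $f(y,r)=F(y+r,y,y-r)$. There are measurable functions $p_1,p_2,p_3:\mathbb H\to[0,1]$ such that:

* **(K1)** $f_y=p_1+p_2+p_3$ and $f_r=p_1-p_3$ almost everywhere.
* **(K2)** $(\partial_r-\partial_y)p_1\ge0$ and $(\partial_r+\partial_y)p_3\le0$ as distributions.
* **(K3)** $p_1\succeq_{w(r)}p_2$ and $p_2\succeq_{w(r)}p_3$ almost everywhere.

If $F(a,b,c)=F(a_+,b_+,c_+)$ and $P(x)=\frac d{dx}F(x,0,0)$, then almost everywhere
$$p_1(y,r)\le P(y+r),\qquad p_3(y,r)=0\ \text{ for }y<r.\tag{3.1}$$

*Proof.* Let $\ell=a-2b+c$ and $\Pi=\{\ell=0\}$. By (P2), $m_{ab}=-F_{ab}$ and $m_{ac}=-F_{ac}$ are nonnegative Radon measures. They satisfy $\partial_cm_{ab}=\partial_bm_{ac}$.

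Test this identity against $\psi\cdot h\chi(\ell/h)$, where $\psi\in C_c^\infty(\mathbb R^3)$ is nonnegative, $\chi\in C_c^\infty(\mathbb R)$ and $\chi'(0)=1$. As $h\to0$, dominated convergence gives
$$\int_\Pi\psi\,dm_{ab}=-2\int_\Pi\psi\,dm_{ac}.$$
Both integrals are nonnegative, so $m_{ab}(\Pi)=m_{ac}(\Pi)=0$.

The functions $F_b$ and $F_c$ are monotone in $a$, and $F_a$ is monotone in $c$. Each therefore has $L^1_{\rm loc}$ traces on $\Pi$ from both sides, taken along almost every parallel plane. The jumps between the two traces are given by $m_{ab}|_\Pi$ and $m_{ac}|_\Pi$, so they vanish. Call the traces of $F_a,F_b,F_c$ respectively $p_1,p_2,p_3$. Translations within $\Pi$ are continuous in $L^1_{\rm loc}$, so we obtain the same traces by approaching $\Pi$ in any fixed transversal direction.

The vectors $\partial_y$ and $\partial_r$ are $(1,1,1)$ and $(1,0,-1)$. The chain rule on almost every parallel plane gives (K1) in the limit. The vectors $\partial_r-\partial_y$ and $\partial_r+\partial_y$ are $(0,-1,-2)$ and $(2,1,0)$, so (P2) gives (K2).

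For (K3), apply (P3) at $(y+r,y,y-r+h)$ and at $(y+r-h,y,y-r)$. In both cases the parameter of $\succeq$ is $w(r)$. Let $h\downarrow0$ along a sequence for which the traces converge almost everywhere.

Finally, under the additional hypothesis, (P2) gives $F_a\le P(a)$, and $F_c=0$ for $c<0$. This proves (3.1). ∎

We call $(f,p_1,p_2,p_3)$ a *flow* if $f$ is Lipschitz and (K1)–(K3) hold, and we call $r$ *time*. One may picture three kinds of particles with densities $p_1,p_2,p_3$ and velocities $-1,0,1$. We record four facts about flows.

**Duality.** The functions
$$\tilde f(y,r)=f(-y,r)+3y,\qquad\tilde p_j(y,r)=1-p_{4-j}(-y,r)$$
form another flow with the same $w$.

**Ordering.** Where $w(r)>0$, (K3) gives
$$\begin{gathered}p_1\ge p_2\ge p_3,\qquad p_2>0\ \Rightarrow\ p_1\ge w,\\ p_1<1\ \Rightarrow\ p_2\le(p_1-w)_+\ \text{ and }\ p_3\le(p_1-2w)_+.\end{gathered}\tag{3.2}$$

**Good times and generic lines.** Call $r$ *good* if it is a Lebesgue point of the $L^1_{\rm loc}(\mathbb R)$-valued maps $r\mapsto p_j(\cdot,r)$, and (K1) and (K3) hold at $(y,r)$ for almost every $y$. Almost every time is good. By averaging in time, (3.1) passes to each good time. Similarly, for good times $r<r'$ and almost every $x$,
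$$p_1(x-r,r)\le p_1(x-r',r'),\qquad p_3(x+r,r)\ge p_3(x+r',r').\tag{3.3}$$

Call $a$ *generic* if the following hold for almost every $r>0$: the function $f$ is differentiable at $(a-r,r)$, (K1) and (K3) hold there, and $a-r$ is a Lebesgue point of each $p_j(\cdot,r)$. By Fubini's theorem, almost every $a$ is generic.

**Free motion.** If $r$ is good and $d>0$, then for every $y$,
$$f(y,r+d)\ge f(y+d,r)-\int_y^{y+d}p_2(\cdot,r)-\int_{y-d}^{y+d}p_3(\cdot,r).\tag{3.4}$$
Indeed, (K1) and (3.3) give $f_r(y,r+\xi)\ge p_1(y+\xi,r)-p_3(y-\xi,r)$ almost everywhere. Integrate over $0<\xi<d$ and use the formula for $f_y$. This proves (3.4) for almost every $y$, and continuity gives every $y$.

### Proof of Theorem 2

The set $E_s$ is a countable union of sets $E_{s'}$ with $s'<s$, so we may assume $0<s<\min\{1,\alpha\}$. Let $0<t<\dim E_s(A)$. Take the profile of Proposition 6, with $f(x,0)=\alpha x$ on $[0,1]$.

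Since $\int_0^1P\le s$, the set $G=\{x\in[0,1]:P(x)\le s\}$ has positive measure. Since $\tau(r)\ge tr$, there are good times $r_k\downarrow0$ with $w(r_k)\ge t$. By (3.1) and (3.2),
$$f_y(x-r_k,r_k)\le s+(s-t)_++(s-2t)_+\qquad\text{for a.e. }x\in G.$$
The functions $f(x-r_k,r_k)$ are uniformly Lipschitz and converge uniformly to $\alpha x$ on $[0,1]$. Their derivatives therefore converge weakly to $\alpha$.

Integrating over $G$ gives $\alpha\le\max\{s,2s-t,3s-3t\}$. As $s<\alpha$, we conclude that $t\le\max\{2s-\alpha,s-\alpha/3\}$. ∎

## 4. Flux across a line

For general sets we must also control the intervals of time on which $w=0$, where (K3) says nothing.

Let $R$ be a nonempty compact set of good times at which $w>0$. Put
$$r_0=\min R,\qquad T(r)=\int_{R\cap[0,r]}w,\qquad r^-=\max(R\cap[0,r])\quad(r\ge r_0).$$

**Lemma 8.** Consider a flow, a generic $a$, a time $r_1>r_0$, and $0<\sigma<1$. Suppose that $P:\mathbb R\to[0,1]$ satisfies
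$$\int_{a-x}^aP\le\sigma x\qquad(x\ge0).\tag{4.1}$$
Suppose also that $p_1(y,r)\le P(y+r)$ for every $r\in R$ and almost every $y$ with $(y,r)$ in the triangle
$$\mathcal T=\{(y,r)\in\mathbb H:\ a-2r_1+r<y<a-r\}.$$
Define
$$n_2(r)=p_2(a-r,r^-),\qquad n_3(r)=p_3(a-2r+r^-,r^-),\qquad I(r)=\max_{0\le\xi\le r}(\sigma\xi-T(\xi)).$$
Then, for $r\in R$ and $r\le r'\le r_1$:

**(a)** $\displaystyle f(a-r',r')\ge f(a-r,r)-\int_r^{r'}(n_2+2n_3)$.

**(b)** $\displaystyle\int_r^{r'}n_j\le I(r')-I(r)$ for $j=2,3$.

Moreover:

**(c)** $n_3\le1-T'$ almost everywhere on $[r_0,r_1]$.

*Proof.* The interval $[r,r']$ consists of its intersection with $R$ and countably many *gaps*. Each gap has its left endpoint in $R$ and its interior disjoint from $R$. Since $f$ and $I$ are Lipschitz, it suffices to prove (a) and (b) on each gap, and in differential form almost everywhere on $R$.

For (a), on a gap use (3.4). On $R$, use $\frac d{dr}f(a-r,r)=-p_2-2p_3$.

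For (b), put
$$q(r)=I(r)-\sigma r+T(r)=\max_{0\le\xi\le r}\int_\xi^r(T'-\sigma)\ \ge0 .$$
We claim that, for $r\in R$ and $0\le x\le2(r_1-r)$,
$$\int_{a-r-x}^{a-r}p_j(\cdot,r)\le\big(\sigma x-(j-1)q(r)\big)_+,\qquad j=2,3.\tag{4.2}$$

*Following a particle backwards.* Let $y$ belong to the essential support of $p_j(\cdot,r)$, with $(y,r)\in\mathcal T$. Let $\Sigma$ be the essential support of $p_3$ in $\mathbb H$. Let $r_*$ be the largest $\xi\in(0,r]$ with $(y,\xi)\in\Sigma$, or $0$ if there is none. If $j=3$, then $r_*=r$, because $r$ is good. Put
$$L(\xi)=\begin{cases}y+\xi,&r_*\le\xi\le r,\\ y-r_*+2\xi,&0\le\xi\le r_*.\end{cases}$$
We show that
$$P(L(\xi))\ge T'(\xi)\qquad\text{for a.e. }\xi\in[0,r].\tag{4.3}$$

Equality of the mixed derivatives of $f$ gives
$$\partial_rp_2=-(\partial_r-\partial_y)p_1-(\partial_r+\partial_y)p_3 .$$
Hence $\partial_rp_2\le0$ off $\Sigma$.

Suppose $r_*<\xi_0<r$, so that $j=2$. A thin open rectangle around $\{y\}\times[\xi_0,r]$ lies in $\mathcal T\setminus\Sigma$. Every neighbourhood of $y$ therefore contains a positive measure set of $y'$ such that $p_2(y',\xi)\ge p_2(y',r)>0$ for almost every $\xi\in[\xi_0,r]$. By (3.2), almost every such $y'$ satisfies $P(y'+\xi)\ge T'(\xi)$ for almost every $\xi\in[\xi_0,r]$. Let $y'\to y$, using continuity of translation in $L^1_{\rm loc}$, and then let $\xi_0\downarrow r_*$. This proves (4.3) on $[r_*,r]$.

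Now suppose $0<\xi_0<r_*$. Since $(y,r_*)\in\Sigma$, (K2) shows that every neighbourhood of $y-r_*$ contains a positive measure set of $z$ such that $p_3(z+\xi,\xi)>0$ for almost every $\xi<\xi_0$. For $z$ close to $y-r_*$, these points lie in $\mathcal T$. By (3.2), almost every such $z$ satisfies $P(z+2\xi)\ge T'(\xi)$ for almost every $\xi<\xi_0$. Let $z\to y-r_*$ and then $\xi_0\uparrow r_*$. This completes the proof of (4.3).

*Proof of (4.2).* Let $g(\xi)=\int_\xi^r(T'-\sigma)$, and choose $\xi\in[0,r]$ with $g(\xi)=q(r)$. Apply (4.1) on $[L(\xi),a]$ and use (4.3). This gives
$$\sigma(a-y-r)-\int_{y+r}^aP\ \ge\ \int_\xi^rL'\,(T'-\sigma).$$
The right side equals $q(r)$ if $\xi\ge r_*$, and $2q(r)-g(r_*)$ if $\xi\le r_*$. It is thus always at least $q(r)$, and it equals $2q(r)$ when $r_*=r$. Since $p_j\le p_1$ at time $r$,
$$\int_y^{a-r}p_j(\cdot,r)\le\sigma(a-r-y)-(j-1)q(r).$$
If the integral in (4.2) is nonzero, let $y$ tend to the infimum of the essential support of $p_j(\cdot,r)$ within $(a-r-x,a-r)$. This proves (4.2).

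*Proof of (b) and (c).* On a gap $[r,r+d]$ we have $I(r+d)-I(r)=(\sigma d-q(r))_+$. So (b) on the gap is (4.2), with $x=d$ for $j=2$ and $x=2d$ for $j=3$.

For almost every $r\in R\cap(0,r_1)$, the Lebesgue point property and (4.1) give $p_1(a-r,r)\le\sigma<1$. Hence
$$n_3(r)\le n_2(r)\le(\sigma-w(r))_+ .$$
This proves (c), since $T'=0$ almost everywhere off $R$.

If $q(r)>0$, then (4.2) and the Lebesgue point property give $n_2(r)=n_3(r)=0\le I'(r)$. At almost every point with $q(r)=0$ we have $q'(r)=0$, so $I'(r)=\sigma-w(r)$. As $I'\ge0$, we again get $n_j(r)\le I'(r)$. ∎

## 5. Proof of Theorem 1

As before, we may assume $0<s<\min\{1,\alpha\}$. By Proposition 6, it suffices to prove the following.

**Proposition 9.** Suppose that a profile satisfies (2.1), with $t>0$ and $s<\min\{1,\alpha\}$. Then
$$t\le\max\{2s-\alpha,\ \tfrac37(3s-\alpha)\}.$$

*Proof.* Note that $s\ge F(0,0,0)\ge0$. Suppose the conclusion fails. Choose $\sigma$ slightly larger than $s$, so that $\sigma<\min\{1,\alpha\}$ and
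$$\alpha>\max\{2\sigma-t,\ 3\sigma-\tfrac73t\}.$$
If $t>\sigma$, replace $t$ by $\sigma$; the inequality remains true. Choose $\lambda$ with
$$(\sigma-\tfrac43t)_+<\lambda\le\min\{\sigma,\ 1-t,\ \alpha-2\sigma+t\}.$$
Decreasing $\alpha$ preserves (2.1), so we may assume
$$\alpha=2\sigma-t+\lambda,\qquad D:=\sigma-\lambda\in[0,\tfrac43t].\tag{5.1}$$

We use the following form of the rising sun lemma twice. The points at which a Lipschitz function first reaches the levels of a nontrivial interval cannot form a null set, since their image is that interval.

**Step 1: the first line.** The function $\sigma x-F(x,0,0)$ is nonpositive for $x\le0$ and positive at $x=1$. Choose a generic $a\in(0,1)$ at which it first reaches some positive level. Then $P=\frac d{dx}F(x,0,0)$ satisfies (4.1), and
$$f(0,a)=F(a,0,0)<\sigma a.\tag{5.2}$$
We will contradict (5.2) by proving that $f(0,a)\ge\sigma a-O(\varepsilon)$ for every small $\varepsilon>0$. The implied constants depend only on $t$.

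By inner regularity, choose a compact set $R\subset(0,a)$ of good times with $w>0$ such that
$$T(r)\ge tr-\varepsilon\qquad(0\le r\le a).\tag{5.3}$$
Then $r_0\le\varepsilon/t$. By (3.1), Lemma 8 applies with $r_1=a$, and $n_3=0$ almost everywhere on $(a/2,a)$. Also $I(a)\le(\sigma-t)a+\varepsilon$.

Put
$$N(r)=\int_{r_0}^r(n_3-\lambda),\qquad r_0\le r\le a/2 .$$
If $\max N=0$, then Lemma 8(a),(b) give
$$f(0,a)\ge f(a-r_0,r_0)-I(a)-\lambda a\ge(\alpha-\sigma+t-\lambda)a-O(\varepsilon)=\sigma a-O(\varepsilon),$$
as required. From now on assume $\max N>0$.

**Step 2: the second line.** Choose a time $m$ at which $N$ first reaches a positive level exceeding $\max N-\varepsilon$, and put $c=a-2m\in[0,a]$. We can choose $m$ so that $-c$ is generic for the dual flow. Then
$$2\int_m^an_3\le\lambda c+2\varepsilon,\qquad\int_r^mn_3\ge\lambda(m-r)\quad(r_0\le r\le m).\tag{5.4}$$

Define $Z(z)=n_3((a-z)/2)$ on $[c,a-2r_0]$, and $Z=1$ elsewhere. By (5.4), $\int_c^{c+x}Z\ge\lambda x$ for all $x\ge0$. For each $r\in R$,
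$$p_3(z+r,r)\ge Z(z)\qquad\text{for a.e. }z\in(c,a-2r).$$
To see this, write $z=a-2\xi$, so that $Z(z)=p_3(z+\xi^-,\xi^-)$ with $\xi^-\ge r$. On each gap, $\xi^-$ is constant and (3.3) applies. For almost every $\xi\in R$, the point $z$ is a Lebesgue point of both $p_3(\cdot+r,r)$ and $p_3(\cdot+\xi,\xi)$, so (3.3) applies again.

Consequently Lemma 8 applies to the dual flow, with
$$(-c,\ m,\ 1-\lambda,\ 1-Z(-\,\cdot))\quad\text{in place of}\quad(a,\ r_1,\ \sigma,\ P).$$
The corresponding function $I$ is $r-J(r)$, where
$$J(r)=\min_{0\le\xi\le r}\big(r-(1-\lambda)\xi+T(\xi)\big).$$

Let $u=m^-$, and let $v$ be the smallest point of $R\cup\{a\}$ with $v\ge m$. Put
$$d=v-u,\qquad X=2(m-u)\le2d,\qquad W=T(u)=T(m)=T(v)\ge tv-\varepsilon,$$
$$M_j(x)=\int_{a-u-x}^{a-u}p_j(\cdot,u).$$
Note that $a-u-X=c+u$. Parts (a) and (b) of the dual lemma on $[r_0,u]$ give
$$f(c+u,u)\ge f(c+r_0,r_0)+3(J(u)-J(r_0))\ge\alpha c+3J(u)-O(\varepsilon).\tag{5.5}$$
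Part (b) on subintervals of $[u,m]$ starting at $u$ gives
$$\begin{aligned}M_1(X)&\ge2(J(m)-J(u)),\\ M_2(X)-M_2(X-x)&\ge J(u+x)-J(u)\qquad(0\le x\le X/2).\end{aligned}\tag{5.6}$$

We need three facts about $J$:
$$J(u)\le\lambda u+W,\qquad J(r)\ge(\lambda+t)r-\varepsilon\quad(r\le a),\qquad J(m)=\lambda m+W.\tag{5.7}$$
The first follows by taking $\xi=u$. The second follows from (5.3) and $\lambda+t\le1$.

For the third, Lemma 8(c) for the original flow and (5.4) give $T(m)-T(\xi)\le(1-\lambda)(m-\xi)$ for $r_0\le\xi\le m$. This extends to $\xi<r_0$, since $T=0$ there. So the minimum defining $J(m)$ is attained at $\xi=m$.

**Step 3: joining the two lines.** Apply Lemma 8(a) to the original flow on $[u,a]$. By Lemma 8(b) and (5.4),
$$\int_u^an_2\le M_2(d)+I(a)-I(v)\le M_2(d)+(\sigma-t)a-\sigma v+W+\varepsilon,$$
$$2\int_u^an_3\le M_3(X)+\lambda c+2\varepsilon .$$
By (K1),
$$f(a-u,u)=f(c+u,u)+M_1(X)+M_2(X)+M_3(X).$$
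Combine these with (5.5), and use $(\alpha-\lambda)c=(2\sigma-t)(a-2m)$. We obtain
$$f(0,a)-\sigma a\ \ge\ \Gamma-(4\sigma-2t)m+\sigma v-W-O(\varepsilon),\tag{5.8}$$
where
$$\Gamma=3J(u)+M_1(X)+M_2(X)-M_2(d).$$

*Case $X\ge d$.* Use (5.6) with $x=X-d$, for which $u+x=2m-v$. With (5.7), this gives
$$\Gamma\ge2J(m)+J(2m-v)\ge2\lambda m+2W+(\lambda+t)(2m-v)-\varepsilon .$$
Since $W\ge tv-\varepsilon$ and $v\ge m$, the right side of (5.8) is at least
$$4(t-D)m+Dv-O(\varepsilon)\ \ge\ (4t-3D)m-O(\varepsilon).$$

*Case $X<d$.* At time $u$ we have $p_2\le p_1$, and $M_1(d)\le\sigma d$ by (4.1). Hence $M_2(d)-M_2(X)\le\sigma d-M_1(X)$. By (5.6) and (5.7),
$$\Gamma\ge3J(u)+2M_1(X)-\sigma d\ge4J(m)-J(u)-\sigma d\ge4\lambda m-\lambda u+3W-\sigma d .$$
So the right side of (5.8) is at least $(2t-4D)m+Du+2W-O(\varepsilon)$. In this case $v>2m-u$, so $W\ge t(2m-u)-\varepsilon$. Since $u\le m$ and $D\le2t$, the right side of (5.8) is at least
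$$(6t-4D)m-(2t-D)u-O(\varepsilon)\ \ge\ (4t-3D)m-O(\varepsilon).$$

By (5.1), $4t-3D\ge0$. In both cases $f(0,a)\ge\sigma a-O(\varepsilon)$. Since $a$ was fixed before $\varepsilon$, this contradicts (5.2). ∎

## 6. Proof of Theorem 4

Assume $0<s<\min\{2,\alpha\}$, and let $t>0$ be smaller than the dimension of the exceptional set. The curve $\gamma^*=\gamma\times\gamma'$ is $C^2$. It is non-degenerate, because its determinant is $\det(\gamma,\gamma',\gamma'')^2$. Also $\gamma^*$ and $(\gamma^*)'$ span $\gamma^\perp$.

Run the proof of Proposition 6 for $\gamma^*$, covering the planar projections by discs in Step 1. It gives a profile satisfying (2.1), with $F(1,1,0)\le s$ in place of $F(1,0,0)\le s$. Put
$$G(a,b,c)=a+b+c+F(1-c,1-b,1-a)-\alpha .$$
Then $(G,\tau)$ is a profile, since this substitution exchanges the two conditions in (P3). Moreover $G(y,y,y)\ge(3-\alpha)y$ on $[0,1]$, and $G(1,0,0)\le1+s-\alpha$.

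The function $G(a_+,b_+,c_+)$ also forms a profile with $\tau$. The only point that needs checking is the first condition of (P3) when $c<0<b$. It follows by letting $c\downarrow0$ in that condition for $G$, since $G_a$ and $G_b$ converge monotonically to the derivatives of $G(\cdot,\cdot,0)$.

Apply Proposition 9 to this profile, with $3-\alpha$ and $1+s-\alpha$ in place of $\alpha$ and $s$. It gives $t\le\max\{2s-\alpha-1,\frac37(3s-2\alpha)\}$. ∎

## 7. Proof of Theorem 3

The construction is a binary-digit version of the classical lattice examples for planar projections. The substitution $\xi=2\tan(\theta/2)$ makes $\gamma_\circ$ a scalar multiple of an invertible linear image of $(1,\xi,\xi^2)$, and the range of $\xi$ contains $[0,1]$. So it suffices to treat $\gamma=(1,\theta,\theta^2)$.

Take $\sigma\in(\alpha/3,s)$ close to $s$. Put
$$t=\max\{2\sigma-\alpha,\sigma-\alpha/3\},\qquad\ell_j=(\sigma-jt)_+\quad(j=0,1,2).$$
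Then $0<t<\sigma$ and $\ell_0+\ell_1+\ell_2=\alpha$.

For $\mathcal D\subset\mathbb N$ let $K(\mathcal D)=\{\sum_{i\in\mathcal D}\epsilon_i2^{-i}:\epsilon_i\in\{0,1\}\}$. Its Hausdorff and packing dimensions are the lower and upper densities of $\mathcal D$. Take a large integer $L_0$, put $L_{k+1}=L_k^4$, and define
$$\mathcal D_j=\bigcup_{k\ge1}\{i\in(L_k^2,L_{k+1}^2]:\ i\bmod L_k<\ell_jL_k\},$$
$$\mathcal R=\bigcup_{k\ge1}\{i\in(L_{k-1}^3,L_k^3]:\ i\bmod L_k\le tL_k\}.$$

The set $\mathcal D_j$ has density $\ell_j$. Hence $A=K(\mathcal D_0)\times K(\mathcal D_1)\times K(\mathcal D_2)$ has $\dim A=\dim_PA=\alpha$.

The set $\mathcal R$ contains every integer in $(L_{k-1}^3,tL_k]$. For $tL_k\le i\le L_k^3$, it has at least $ti-o(i)$ elements up to $i$. Hence $\dim K(\mathcal R)\ge t$.

Fix $\theta\in K(\mathcal R)$, and put $L=L_k$ and $n=L^3$. Write $x\in A$ as $x'+x''$, where $x'$ consists of the digits in positions up to $L^2$. There are $2^{o(n)}$ choices of $x'$. Multiplying out without carrying gives
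$$x_0''+\theta x_1''+\theta^2x_2''=\sum_ic_i2^{-i},\qquad c_i\in\mathbb Z,\quad0\le c_i\le3i^2 .$$
Every element of $\mathcal R\cap[1,n]$ has residue at most $tL$ modulo $L$. Also $\ell_j+jt=\sigma$ whenever $\mathcal D_j$ is nonempty. So for $i\le n$, we have $c_i=0$ unless $i\bmod L\le\sigma L$.

Each of the at most $L^2+1$ periods thus contributes one of $O(n^22^{\sigma L})$ possible values. The terms with $i>n$ sum to $O(n^22^{-n})$. It follows that
$$|\rho_\theta(A)|_{2^{-n}}\le2^{\sigma n+o(n)}.$$
Letting $k\to\infty$ gives $\dim\rho_\theta(A)\le\sigma<s$. Therefore $K(\mathcal R)\subset E_s(A)$, and $\dim E_s(A)\ge t$. Taking $\sigma$ close enough to $s$ proves the theorem. ∎
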